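\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\tS}{\widetilde S}
\newcommand{\tM}{\widetilde M}
\newcommand{\geo}{\mathsf g}
\newcommand{\cO}{\mathcal O}
\newcommand{\Sl}{\mathcal S}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Horocycle orbit closures on abelian covers]{Horocycle orbit closures on abelian covers\\ of surfaces of negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

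\begin{abstract}
We determine the closure of every horocycle on every $\Z^d$-cover of a compact surface of negative, possibly variable, curvature. Unless the geodesic ray of $x$ is asymptotic to a closed geodesic of the base, the closure of the horocycle of $x$ consists of the vectors whose Busemann function is at most that of $x$. Every proper orbit closure is given by an explicit formula, in terms of a geodesic lamination attached to a face of the dual stable norm, and has Hausdorff dimension $1$ or $2$. For $d=1$ and constant curvature, this is the classification of Farre, Landesberg and Minsky. The proof shows that the homology carried by a lamination can be added to, and removed from, a geodesic following it at arbitrarily small cost.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A basic problem about a flow is to determine the closure of each of its orbits. For the horocycle flow on a compact surface of negative curvature, every orbit is dense \cite{Hed,Ebe}. For unipotent flows on homogeneous spaces of finite volume, every orbit closure is a homogeneous submanifold \cite{Rat}. In infinite volume both statements fail, and the standard test case is the horocycle flow on an abelian cover of a compact surface.

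The measurable theory of this flow is well developed. Its ergodic invariant Radon measures were constructed by Babillot and Ledrappier \cite{BL} and classified by Sarig \cite{Sar}. For hyperbolic surfaces, Sarig and Schapira characterized their generic points \cite{SS}. The asymptotics of ergodic integrals were found by Ledrappier and Sarig \cite{LS} and, for the unit speed flow in variable curvature, by Castorrini and Ravotti \cite{CR}.

Much less is known on the topological side. By theorems of Eberlein \cite{Ebe} and Dal'bo \cite{Dal}, a horocycle is dense unless the corresponding geodesic ray minimizes distance up to a bounded error. Such rays always exist, and the asymptotic results above say little about their horocycles: the main term in \cite{CR}, for instance, is then much smaller than the error term. The closures of these horocycles were first described by Farre, Landesberg and Minsky \cite{FLM1,FLM2}, who classified them on $\Z$-covers of compact hyperbolic surfaces. They are not manifolds, and they depend delicately on the metric. On general hyperbolic surfaces of infinite type even their dimension need not be an integer \cite{DFLM}. To our knowledge, no classification was known for $d\geq2$, or in variable curvature.

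In this paper we determine all horocycle orbit closures on all $\Z^d$-covers, for every metric of negative curvature. Outside countably many weak stable leaves, the answer is an inequality between Busemann functions (Theorem~\ref{thm:A}). A formula valid for every non-dense orbit is given in Theorem~\ref{thm:B}. It implies that orbit closures are organized by the faces of the dual stable norm and have integer Hausdorff dimension (Theorem~\ref{thm:C}). On the maximal abelian cover we obtain a trichotomy in which each case occurs for every metric (Theorem~\ref{thm:D}).

We take from \cite{FLM1,FLM2} the notion of slack and the function $\beta$ below, the use of pseudo-orbits with small total error, and the idea of describing an orbit closure by paths between the components of a lamination. The relation between Aubry sets and faces of the stable norm comes from the work of Mather, Bangert and Massart \cite{Mat,Ban,Mas1,Mas2}.

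Two difficulties arise when $d\geq2$. The first is drift. A vector $y$ lies in the closure of the horocycle of $x$ when a small perturbation of the geodesic of $y$ catches up with that of $x$. On a $\Z$-cover, two almost minimizing rays going to the same end stay a bounded distance apart. In higher rank they can separate without bound, even when they follow the same lamination. We cancel this drift by inserting closed pseudo-orbits and by rearranging pieces of the geodesic of $x$. At precision $\eps$ a lamination has only polylogarithmic complexity, and Steinitz's lemma shows that polylogarithmically many operations suffice. Their total cost therefore tends to zero.

The second difficulty is that homology can be removed only if it is carried by the limit set of $x$. Drift acquired along another lamination has to be cancelled by travelling along further ones. This leads to a convexity condition, which we call being \emph{balanced}. It is automatic for $d=1$, and in general it selects exactly the laminations that contribute to the orbit closure.

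\subsection{Organization of the paper}
Section~\ref{sec:results} describes the setting and states the results. Section~\ref{sec:slack} relates orbit closures to pseudo-orbits and introduces the relevant laminations. In Section~\ref{sec:homology} we show that the homology they carry can be inserted and deleted cheaply. Section~\ref{sec:balanced} studies balanced laminations, and Section~\ref{sec:proofs} contains the proofs of the theorems. Two standard estimates are proved in Appendix~\ref{sec:app}.

\section{Setting and results}\label{sec:results}

\subsection{Geodesic and horocycle flows}
Let $S$ be a compact, connected, oriented surface with a smooth metric of negative curvature, and let $\D$ be its universal cover. We give $M=T^1S$ the Sasaki metric. The geodesic flow $\geo_t$ is Anosov, and the orbits of the stable horocycle flow are its strong stable manifolds. We use the same notation on covers of $S$. For a unit vector $x$ we write
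\[
W(x)=\{y: d(\geo_ty,\geo_tx)\to0\text{ as }t\to+\infty\},\qquad \cO(x)=\overline{W(x)},
\]
and we denote by $x_t$ the foot point of $\geo_tx$. Thus $\geo_t\cO(x)=\cO(\geo_tx)$, and $y\in\cO(x)$ implies $\cO(y)\subset\cO(x)$.

A \emph{chain} is a finite sequence of orbit segments of $\geo_t$, called \emph{links}, each of duration at least $1$. Its \emph{jumps} are the distances from the end of each link to the beginning of the next. A chain \emph{from $v$ to $w$} begins at $v$ and has a last jump to $w$; it is \emph{closed} if $w=v$. The \emph{cost} of a chain is the sum of its jumps, and an \emph{$\eps$-chain} has all its jumps less than $\eps$. Jumps will always be small, and we fill them with short arcs to regard chains as paths.

A chain lies \emph{in} a compact invariant set $\nu$ if all its links do. The set $\nu$ is \emph{chain recurrent} if each of its points lies on a closed $\eps$-chain in $\nu$, for every $\eps>0$. In that case any two points of a connected component are joined by $\eps$-chains in $\nu$. Limit sets of orbits in $M$ are connected and chain recurrent. By the \emph{closing lemma}, a closed $\eps$-chain with $\eps$ small is freely homotopic to a closed orbit at Hausdorff distance $O(\eps)$ from it. See \cite{FH} for these facts.

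\subsection{Abelian covers}
Let $\tS\to S$ be a connected regular cover with deck group $G\cong\Z^d$, $d\geq1$, written additively. Let $p\colon\tM=T^1\tS\to M$ be the induced cover. A loop $\gamma$ in $S$ or in $M$ has a class $[\gamma]\in G$. For $x\in\tM$ we denote by $\omega(x)$ and $\alpha(x)$ the forward and backward limit sets of $p(x)$ in $M$.

The \emph{Busemann function} of $x\in\tM$ is the increasing limit
\[
b_x(q)=\lim_{t\to\infty}\big(t-d(q,x_t)\big)\in(-\infty,+\infty],\qquad q\in\tS.
\]
It is finite everywhere or nowhere, and $x$ is \emph{quasi-minimizing} if it is finite. The group $\pi_1(\tS)$ is a nontrivial normal subgroup of $\pi_1(S)$, so its limit set is the whole circle. The theorem of Eberlein and Dal'bo \cite{Ebe,Dal} then reads
\begin{equation}\label{eq:ED}
\cO(x)=\tM\quad\Longleftrightarrow\quad x\text{ is not quasi-minimizing}.
\end{equation}

The stable norm $\|h\|=\lim_n d(q,(nh)\cdot q)/n$ extends from $G$ to $G\otimes\R$. The unit ball of the dual norm on $G^*=\operatorname{Hom}(G,\R)$ is
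\[
B=\{c\in G^*: c([\gamma])\leq\ell(\gamma)\text{ for every closed geodesic }\gamma\}.
\]
Fix $q_0\in\tS$. For $c\in B$ put $u_c(q)=\sup_{h\in G}\big(c(h)-d(q,h\cdot q_0)\big)$. This function is $1$-Lipschitz, vanishes at $q_0$, and satisfies $u_c(h\cdot q)=u_c(q)+c(h)$. The \emph{slack} of an orbit segment is
\[
\Sl_c(x,[a,b])=b-a-u_c(x_b)+u_c(x_a)\geq0 .
\]
It is additive and $G$-invariant, so it is defined for segments, rays and complete orbits in $M$ as well. A closed orbit $\gamma$ has slack $\ell(\gamma)-c([\gamma])$. We set
\[
\beta_c(x)=\lim_{t\to\infty}\big(u_c(x_t)-t\big)=u_c(x_0)-\Sl_c(x,[0,\infty)),\qquad F(x)=\{c\in B:\beta_c(x)>-\infty\}.
\]
We will see that $F(x)$ is nonempty exactly when $x$ is quasi-minimizing, and that it is then a face of $B$.

\subsection{Laminations and itineraries}
The \emph{Aubry set} $\lambda_c\subset M$ of $c\in B$ is the set of limits of vectors lying on closed orbits whose slack tends to zero. It is the set of positive unit tangent vectors to an oriented geodesic lamination, and it contains $\omega(x)$ whenever $c\in F(x)$ (Lemma~\ref{lem:aubry}). By a \emph{sublamination} of $\lambda_c$ we mean a nonempty compact invariant chain recurrent subset. There are only finitely many. A sublamination is a \emph{multicurve} if all its orbits are closed.

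For a sublamination $\nu$, let $H(\nu)\subset G$ be the subgroup generated by the classes of loops in a small neighbourhood of $\nu$. It does not depend on the neighbourhood, once this is small enough (Lemma~\ref{lem:H}). Each small connected neighbourhood of a component of $\nu$ therefore lifts homeomorphically to $\tM/H(\nu)$. We call \emph{sheets} the components of the preimage of $\nu$ in $\tM/H(\nu)$. If $\omega(z)\subset\nu$, the orbit of $z$ approaches a single sheet $z^+$ in the future. If $\alpha(z)\subset\nu$, it approaches a single sheet $z^-$ in the past.

Let $\nu$ contain $\omega(x)$ and $\omega(y)$. A \emph{$\nu$-itinerary from $y$ to $x$} is a sequence $z_1,\dots,z_k\in\tM$, $k\geq0$, of vectors whose complete orbits have finite slack and have both limit sets in $\nu$, such that
\[
y^+=z_1^-,\qquad z_i^+=z_{i+1}^-\quad(1\leq i<k),\qquad z_k^+=x^+,
\]
and every component of $\nu$ lies under one of the sheets $y^+,z_1^+,\dots,z_k^+$. For $k=0$ the requirement is that $\nu$ be connected and $y^+=x^+$. The \emph{slack} of the itinerary is $\sum_i\Sl_c(z_i,\R)$.

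Finally, a sublamination $\nu\supset\omega(x)$ is \emph{balanced for $x$} if, for every small $\eps>0$, each element of $H(\nu)$ is the sum of an element of $H(\omega(x))$ and of finitely many classes of closed $\eps$-chains in $\nu$. Chains follow the direction of the flow, and no subtraction is allowed here. The set $\omega(x)$ itself is always balanced.

\subsection{The results}
Our first result needs none of the terminology of the last subsection.

\begin{bigthm}\label{thm:A}
Let $\tS$ be a $\Z^d$-cover of a compact negatively curved surface $S$, and let $x\in\tM$. If the geodesic ray of $p(x)$ is not asymptotic to a closed geodesic of $S$, then
\[
\cO(x)=\{y\in\tM: b_y\leq b_x\text{ on }\tS\}.
\]
Moreover, for arbitrary $x,y\in\tM$, we have $\cO(x)=\cO(y)$ if and only if $b_x=b_y$.
\end{bigthm}

The second result, together with \eqref{eq:ED}, determines every orbit closure.

\begin{bigthm}\label{thm:B}
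Let $x\in\tM$ be quasi-minimizing and let $c\in F(x)$. A vector $y$ belongs to $\cO(x)$ if and only if $c\in F(y)$ and there are
\begin{itemize}
\item a sublamination $\nu\supset\omega(x)\cup\omega(y)$ of $\lambda_c$ which is balanced for $x$, and
\item a $\nu$-itinerary from $y$ to $x$, of slack $s$,
\end{itemize}
such that
\[
\beta_c(y)-\beta_c(x)=s\quad\text{if $\nu$ is a multicurve},\qquad\quad \beta_c(y)-\beta_c(x)\geq s\quad\text{otherwise}.
\]
\end{bigthm}

\begin{remark}[Balanced multicurves]
Suppose that $\omega(x)$ is a closed orbit $\gamma_0$ and that $\nu=\gamma_0\cup\dots\cup\gamma_m$ is a multicurve. Then $\nu$ is balanced exactly when $\sum_{i\geq1}n_i[\gamma_i]\in\Z[\gamma_0]$ for some positive integers $n_i$.
\end{remark}

\begin{remark}[The case $d=1$]
Here $H(\omega(x))$ has finite index in $G$, so every sublamination containing $\omega(x)$ is balanced and has finitely many sheets. Theorem~\ref{thm:B} becomes a description by paths in a graph with finitely many vertices, as obtained in constant curvature in \cite{FLM2}.
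\end{remark}

The shape of $\cO(x)$ is governed by the lamination $\lambda(x)=\bigcap_{c\in F(x)}\lambda_c$.

\begin{bigthm}\label{thm:C}
Let $x\in\tM$ be quasi-minimizing.
\begin{itemize}
\item[(i)] The geodesic orbit of $y$ meets $\cO(x)$ if and only if $F(y)\supset F(x)$.
\item[(ii)] If $\lambda(x)$ is a multicurve, then $\cO(x)$ is a countably infinite union of horocycles.
\item[(iii)] Otherwise $\cO(x)$ has Hausdorff dimension $2$. For each $y$ with $F(y)\supset F(x)$, the set $\{t:\geo_ty\in\cO(x)\}$ is the union of a half-line $[\rho,\infty)$ and a bounded countable set.
\item[(iv)] Up to the geodesic flow and deck transformations, $\cO(x)$ depends only on $\omega(x)$.
\end{itemize}
In particular, every horocycle orbit closure in $\tM$ has Hausdorff dimension $1$, $2$ or $3$, and none is a minimal set.
\end{bigthm}

On the maximal abelian cover, the dimension can be read directly from the ray of $x$.

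\begin{bigthm}\label{thm:D}
Suppose that $G=H_1(S,\Z)$. Each $x\in\tM$ is of exactly one of the following types.
\begin{itemize}
\item[(1)] It is quasi-minimizing, $p(x)$ is asymptotic to a closed geodesic, and $\cO(x)$ is a countably infinite union of horocycles.
\item[(2)] It is quasi-minimizing, $p(x)$ is not asymptotic to a closed geodesic, and $\cO(x)=\{y:b_y\leq b_x\}$ has Hausdorff dimension $2$.
\item[(3)] It is not quasi-minimizing, and $\cO(x)=\tM$.
\end{itemize}
All three types occur for every metric of negative curvature on $S$.
\end{bigthm}

\begin{remark}[Deck group and dimension]
A regular cover with infinite virtually abelian deck group is a $\Z^d$-cover of a finite cover of $S$, so Theorems~\ref{thm:A}--\ref{thm:C} apply to it. The proofs use commutativity to reorder pieces of orbits, and they use dimension two through the structure of geodesic laminations. We make no claim for other deck groups or in higher dimension.
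\end{remark}

\section{Slack and the Aubry set}\label{sec:slack}

The letter $C$ denotes constants that may change from line to line, and $a>0$ is a contraction rate for the geodesic flow. Fix a smooth map $\Theta\colon\tS\to G\otimes\R$ with $\Theta(h\cdot q)=\Theta(q)+h$. The function $u_c-c\circ\Theta$ is $G$-invariant and bounded uniformly in $c\in B$. Hence
\begin{equation}\label{eq:theta}
\Sl_c(x,[0,t])=t-c\big(\Theta(x_t)-\Theta(x_0)\big)+O(1).
\end{equation}

\begin{lemma}\label{lem:F}
The set $F(x)$ is convex, and it is nonempty if and only if $x$ is quasi-minimizing. We have $\beta_c(\geo_tx)=\beta_c(x)+t$, and $\beta_c\geq\beta_c(x)$ on $\cO(x)$.
\end{lemma}

\begin{proof}
Convexity follows from \eqref{eq:theta}. If $c\in F(x)$, then $d(x_0,x_t)\geq u_c(x_t)-u_c(x_0)\geq t-C$. For the converse we use Burago's bounded distance theorem \cite{Bur,CS}, which states that $d(q,q')=\|\Theta(q')-\Theta(q)\|+O(1)$ on $\tS$. If $x$ is quasi-minimizing, then for every $T$ there is $c_T\in B$ with $c_T(\Theta(x_T)-\Theta(x_0))\geq T-C$. By \eqref{eq:theta} and the positivity of slack,
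\[
t-c_T\big(\Theta(x_t)-\Theta(x_0)\big)\leq C\qquad\text{for }0\leq t\leq T.
\]
Any limit point of $c_T$ belongs to $F(x)$. Finally, $\beta_c$ is constant on horocycles, and it is upper semicontinuous as a decreasing limit of continuous functions.
\end{proof}

The slack of a chain is the sum of the slacks of its links. A \emph{route from $y$ to $x$} is a chain in $\tM$ that begins at $y$ and whose last link is a ray $\{\geo_tx:t\geq T\}$. When $c\in F(x)\cap F(y)$, the \emph{excess} of the route is its slack minus $\Sl_c(y,[0,\infty))$.

\begin{lemma}\label{lem:route}
Let $c\in F(x)\cap F(y)$. If there are routes from $y$ to $x$ whose cost tends to $0$ and whose excess tends to $\beta_c(y)-\beta_c(x)$, then $y\in\cO(x)$.
\end{lemma}

\begin{proof}
Consider a route of cost $\delta$ whose last link begins at $\geo_Tx$ and whose other links have total duration $T'$. Since $u_c$ is $1$-Lipschitz, its slack is $T'-T+u_c(y_0)-\beta_c(x)+O(\delta)$. Its excess is therefore $T'-T+\beta_c(y)-\beta_c(x)+O(\delta)$, so $T'-T\to0$ along the given routes. Lemma~\ref{lem:shadow} gives $z$ and $\sigma$ with $d(z,y)+|\sigma|=O(\delta)$ and $\geo_{\sigma+T'-T}z\in W(x)$.
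\end{proof}

A closed geodesic is the shortest loop in its free homotopy class. Hence the closed orbit which the closing lemma associates with a closed chain satisfies
\begin{equation}\label{eq:closing}
\text{slack of the orbit}\leq\text{slack of the chain}+2\,(\text{cost of the chain}).
\end{equation}

\begin{lemma}\label{lem:aubry}
The set $\lambda_c$ is compact, invariant and chain recurrent. Its orbits have zero slack, and the foot point map is injective on it. For every open $O\supset\lambda_c$ there is $C$ such that an orbit segment of slack $s$ spends time at most $C(1+s)$ outside $O$, and a closed orbit of slack $s$ spends time at most $Cs$ outside $O$. In particular, $\omega(x)\subset\lambda_c$ if $c\in F(x)$.
\end{lemma}

\begin{proof}
Compactness and invariance are clear. Let $v\in\lambda_c$ be a limit of points on closed orbits $\gamma_k$ with slack tending to zero. The lengths of the $\gamma_k$ are bounded below, so each segment of the orbit of $v$ has zero slack. A Hausdorff limit of the $\gamma_k$ is a chain recurrent subset of $\lambda_c$ containing $v$. If two different vectors of $\lambda_c$ had the same foot point, switching from one orbit to the other would give a path in $\tS$ with a corner along which $u_c$ grows at unit speed. Such a path would be minimizing, which is impossible.

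Suppose that, for every $k$, some segment of slack $s_k$ spends time at least $k(1+s_k)$ outside $O$. Cut it into at most $1+\sqrt k\,s_k$ pieces of slack at most $k^{-1/2}$. One piece spends time at least $\sqrt k$ outside $O$. It therefore contains two points outside $O$, at least one unit of time apart, whose distance tends to zero with $k$. By \eqref{eq:closing} these points accumulate on $\lambda_c$, a contradiction.

By the definition of $\lambda_c$, there is $s_0>0$ such that closed orbits of slack less than $s_0$ lie in $O$. For the other closed orbits, the bound just proved gives $C(1+s)\leq C's$.
\end{proof}

We use two classical facts about laminations.
\begin{itemize}
\item[(L1)] A geodesic lamination of $S$ is nowhere dense and has finitely many complementary regions. It is the union of finitely many minimal sets and finitely many other leaves \cite{CEG}.
\item[(L2)] Let $K\subset\D$ be compact. For $T\geq1$, there are at most $CT^C$ elements $\gamma\in\pi_1(S)$ such that $K$ is joined to $\gamma K$ by a segment, of length at most $T$, of a lift of a simple complete geodesic \cite{BS}.
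\end{itemize}
Both are usually stated for hyperbolic metrics. They hold in our setting because geodesics of $\D$ with the same endpoints, for two negatively curved metrics on $S$, are at uniformly bounded distance, and because crossing depends only on the endpoints. By (L1), $\lambda_c$ has finitely many compact invariant subsets.

We also record two elementary observations about a compact invariant set $\nu\subset M$.
\begin{itemize}
\item[(O1)] For every $\eps>0$ there is $r>0$ such that each orbit segment of duration at least $1$ in the $r$-neighbourhood of $\nu$ stays within $\eps$ of an $\eps$-chain in $\nu$. Indeed, cut it into pieces of duration between $1$ and $2$, and move the initial point of each to a nearest point of $\nu$. The same holds for closed orbits and closed chains.
\item[(O2)] Let $r$ be small. If a ray or a closed orbit spends time $\tau$ outside the $r/2$-neighbourhood of $\nu$, then the times at which it is outside the $r$-neighbourhood are covered by at most $2\tau/r$ intervals of length $2$. This holds because the flow has unit speed.
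\end{itemize}

\section{The homology carried by a lamination}\label{sec:homology}

Throughout this section $\nu$ is a sublamination of $\lambda_c$.

\begin{lemma}\label{lem:H}
The subgroup $H(\nu)$ is well defined. For every small $\eps$, it is generated as a group by the classes of closed $\eps$-chains in $\nu$.
\end{lemma}

\begin{proof}
Choose decreasing compact subsurfaces $R_k\subset S$ forming a basis of neighbourhoods of the projection of $\nu$. The quotient of $H_1(S,\Z)$ by the image of $H_1(R_k,\Z)$ embeds in
\[
H_1(S,R_k;\Z)\cong H^1(\overline{S\setminus R_k},\Z),
\]
which is torsion free. These images are thus decreasing direct summands of $H_1(S,\Z)$, and they stabilize. Let $H(\nu)$ be the image in $G$ of their common value.

A loop close to $\nu$ projects into $R_k$, so its class lies in $H(\nu)$. Conversely, a loop in $R_k$, for $k$ large, is homotopic to a polygon with short sides and with vertices in the projection of one component of $\nu$. The foot point map is a homeomorphism from $\nu$ onto its image. The polygon therefore lifts to a polygon $w_0,\dots,w_m=w_0$ in $\nu$ with sides less than $\eps/2$. This proves the first assertion.

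Choose $\eps/2$-chains $A_i$ from $w_0$ to $w_i$ and $B_i$ from $w_i$ to $w_0$, in $\nu$, with $A_m=A_0$. The class of the polygon is $\sum_{i<m}\big([A_iB_{i+1}]-[A_{i+1}B_{i+1}]\big)$, and each term is the class of a closed $\eps$-chain.
\end{proof}

\subsection{Short chains}
For small $\eps$ there is a set $V\subset\nu$ with
\begin{equation}\label{eq:net}
n:=\#V\leq C\big(\log(1/\eps)\big)^C
\end{equation}
such that every orbit segment of duration $1$ in $\nu$ passes within $\eps$ of $V$. To see this, take $T=C\log(1/\eps)$ and lift each $v\in\nu$ to a vector over a compact fundamental domain $K\subset\D$. Sort these vectors according to the translates of $K$ containing $v_{-T}$ and $v_T$. By (L2) there are at most $CT^C$ groups. Two vectors $v,w$ in the same group satisfy $d(\geo_tv,\geo_{t+\sigma}w)\leq Ce^{-aT}$ for $|t|\leq1$ and some $|\sigma|\leq C$. It suffices to choose one $w$ in each group and to put in $V$ the points $\geo_jw$ with $j\in\Z$ and $|j|\leq C+1$.

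Call a chain \emph{short} if it is a $4\eps$-chain in $\nu$ with at most $n+1$ links, each of duration at most $3$. A short chain has cost at most $C\eps n$, and the class of a short closed chain has norm at most $Cn$.

\begin{lemma}\label{lem:short}
Any two points of a component of $\nu$ are joined by a short chain. Moreover, there is $\eps'>0$ such that the class of every closed $\eps'$-chain in $\nu$ is a sum of classes of short closed chains, each beginning within $2\eps$ of $V$.
\end{lemma}

\begin{proof}
Parametrize an $\eps'$-chain in $\nu$ by time, as $\xi(t)$. If $\eps'$ is small, then $d(\geo_s\xi(t),\xi(t+s))<\eps/2$ for $0\leq s\leq3$. We can therefore cut the chain at times $t_i$, with $1\leq t_{i+1}-t_i\leq3$, at which it is within $3\eps/2$ of points $v_i\in V$. For a closed chain we first move the origin of time to such a point. For an open chain we also keep its two ends.

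Replace each piece by the orbit segment with the same initial point and duration. This does not change the homotopy class. The new links run from within $2\eps$ of $v_i$ to within $2\eps$ of $v_{i+1}$. A link ending near $v\in V$ may be followed by any link beginning near $v$, with a jump less than $4\eps$. Erasing the loops of the walk $(v_i)$ proves the first assertion. Decomposing a closed walk into simple cycles proves the second.
\end{proof}

The following use of Steinitz's lemma is borrowed from integer programming \cite{EW}.

\begin{lemma}\label{lem:steinitz}
Let $A\subset G$ consist of vectors of norm at most $R$, where $R\geq1$. If $h$ is a sum of elements of $A$, then it is a sum of at most $CR^d(1+\|h\|)$ of them.
\end{lemma}

\begin{proof}
Write $h=h_1+\dots+h_m$ with $h_i\in A$ and $m$ minimal. The vectors $h_i-h/m$ have sum zero and norm at most $2R$. By Steinitz's lemma \cite{GS}, they can be ordered so that all their partial sums have norm at most $2dR$. The partial sums of the $h_i$ then lie within $2dR$ of the segment $[0,h]$. By minimality they are distinct lattice points.
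\end{proof}

\begin{proposition}\label{prop:cheap}
For every $h\in H(\nu)$ and $\delta>0$, we can write $h=\sum_i\pm[\gamma_i]$, where the $\gamma_i$ are closed chains in $\nu$ of total cost less than $\delta$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:H} and~\ref{lem:short}, the classes of short closed chains and their negatives generate $H(\nu)$ as a semigroup. By Lemma~\ref{lem:steinitz}, at most $Cn^d(1+\|h\|)$ of them are needed to represent $h$. Their total cost is at most $C\eps n^{d+1}(1+\|h\|)$, which tends to zero with $\eps$ by \eqref{eq:net}.
\end{proof}

\begin{corollary}\label{cor:equal}
If $\nu\subset\lambda_c\cap\lambda_{c'}$, then $c=c'$ on $H(\nu)$.
\end{corollary}

\begin{proof}
For a closed chain $\gamma$ in $\nu$, both $c([\gamma])$ and $c'([\gamma])$ differ from its duration by at most its cost. Apply Proposition~\ref{prop:cheap}.
\end{proof}

\subsection{Insertion and deletion along a ray}
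The next result allows us to disregard $H(\omega(x))$ when constructing routes to $x$.

\begin{proposition}\label{prop:edit}
Let $c\in F(x)$, $h\in H(\omega(x))$, $T\geq0$ and $\delta>0$. There is a route from $\geo_Tx$ to $h\cdot x$ of cost less than $\delta$ and slack at most $\Sl_c(x,[T,\infty))$.
\end{proposition}

\begin{proof}
Let $\gamma$ be a closed chain in $\omega(x)$, with links $e_1,\dots,e_m$ and small cost. We modify the ray of $p(x)$ on a bounded time interval, as late as we like, so that its lift ends on the ray of $[\gamma]\cdot x$ or of $(-[\gamma])\cdot x$. The cost of the modification will be arbitrarily close to the cost of $\gamma$.

To add $[\gamma]$, insert $\gamma$ at a time when the ray is very close to its initial point.

To subtract $[\gamma]$, use the fact that the ray follows each $e_i$ arbitrarily closely at arbitrarily late times. It therefore contains a portion
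\[
e_1'\,\pi_1\,e_1''\;\sigma_1\;e_2'\,\pi_2\,e_2''\;\sigma_2\;\cdots\;\sigma_{m-1}\;e_m'\,\pi_m\,e_m'' ,
\]
where $e_i'$ and $e_i''$ are very close to $e_i$, and $\pi_i,\sigma_i$ are the intervening segments, of duration at least $1$. Replace this portion by
\[
e_1''\,\sigma_1\,e_2''\,\sigma_2\,\cdots\,\sigma_{m-1}\,e_m''\;\;\pi_m\,\pi_{m-1}\cdots\pi_1 .
\]
The jumps up to the beginning of $\pi_m$ are as small as we like. The segment $\pi_i$ runs from near the end of $e_i$ to near its beginning. Hence the jump from $\pi_i$ to $\pi_{i-1}$, and the final jump from $\pi_1$ back to the ray, are close to the jumps of $\gamma$, taken in reverse. The new chain omits $e_1',\dots,e_m'$ and uses every other piece once. Since $G$ is abelian, its class has changed by $-[\gamma]$.

Now write $h$ as in Proposition~\ref{prop:cheap}, with total cost less than $\delta/2$. Perform the corresponding modifications on disjoint time intervals after $T$. The links of the resulting route lie in $\omega(x)$ or are disjoint pieces of the ray of $\geo_Tx$, which gives the bound on the slack.
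\end{proof}

\section{Balanced laminations}\label{sec:balanced}

We fix a quasi-minimizing $x$ and put $\Lambda=\omega(x)$. Balanced will mean balanced for $x$. We say that $\phi\in G^*$ is \emph{$\eps$-nonnegative on $\nu$} if it is nonnegative on the class of every closed $\eps$-chain in $\nu$.

\begin{lemma}\label{lem:dual}
A sublamination $\nu\supset\Lambda$ is balanced if and only if, for every small $\eps$, each $\phi\in G^*$ which vanishes on $H(\Lambda)$ and is $\eps$-nonnegative on $\nu$ vanishes on $H(\nu)$.
\end{lemma}

\begin{proof}
Let $P$ be the semigroup generated by $H(\Lambda)$ and the classes of closed $\eps$-chains in $\nu$. By Lemma~\ref{lem:H} it generates $H(\nu)$ as a group. If $P=H(\nu)$, a functional nonnegative on $P$ vanishes on it.

Conversely, suppose that every such functional vanishes on $H(\nu)$. The convex cone generated by $P$ is then dense in $H(\nu)\otimes\R$, hence equal to it. For $h\in P$, the vector $-h$ is a nonnegative real combination of elements of $P$, and so also a nonnegative rational one. Thus $-mh\in P$ for some integer $m\geq1$, and $-h=(m-1)h-mh\in P$.
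\end{proof}

\begin{lemma}\label{lem:lower}
Let $\phi$ be $\eps$-nonnegative on $\nu$. There are a neighbourhood $O$ of $\nu$ and a constant $C$ such that $\phi$ is nonnegative on closed orbits in $O$, and
\[
\phi\big(\Theta(z_t)-\Theta(z_0)\big)\geq-C
\]
whenever $t\geq0$ and the orbit segment from $z$ to $\geo_tz$ projects into $O$. In particular, if $\phi$ vanishes on $H(\Lambda)$, then $\phi(\Theta(x_t))$ is bounded for $t\geq0$.
\end{lemma}

\begin{proof}
By (O1), a closed orbit in $O$ is homotopic to a closed $\eps$-chain in $\nu$. Likewise, a segment in $O$ of duration at least $1$ is close to an $\eps/2$-chain in $\nu$. By Lemma~\ref{lem:short} we can close this chain with an $\eps/2$-chain of bounded duration. The resulting class differs from $\Theta(z_t)-\Theta(z_0)$ by a bounded amount. For the last assertion, apply the first to $\pm\phi$ and $\Lambda$.
\end{proof}

\begin{proposition}\label{prop:insert}
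Let $\nu$ be balanced, with components $\nu_1,\dots,\nu_m$, and let $v_j\in\nu_j$. For every $h\in H(\nu)$ and $\delta>0$, there are closed chains $\gamma_j$ in $\nu_j$, based at $v_j$, of total cost less than $\delta$ and with $\sum_j[\gamma_j]\in h+H(\Lambda)$.
\end{proposition}

\begin{proof}
Take $\eps,V,n$ as in \eqref{eq:net}. By concatenating short chains, form a closed chain based at $v_j$ that visits every point of $V\cap\nu_j$. These $m$ chains have total cost at most $C\eps n^2$. Their total class $\kappa$ lies in $H(\nu)$ and satisfies $\|\kappa\|\leq Cn^2$.

Fix a finite symmetric generating set of $H(\Lambda)$. Since $\nu$ is balanced, Lemma~\ref{lem:short} shows that $h-\kappa$ is a sum of these generators and of classes of short closed chains beginning within $2\eps$ of $V$. By Lemma~\ref{lem:steinitz}, at most $Cn^{d+2}(1+\|h\|)$ terms are needed. Insert each of these short chains at the corresponding point of $V$. The total class now lies in $h+H(\Lambda)$. The total cost is at most $C\eps n^{d+3}(1+\|h\|)$, which tends to zero with $\eps$.
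\end{proof}

We now identify $\lambda(x)$. The perturbation of $c$ in the proof is of the kind used by Massart \cite{Mas2}.

\begin{proposition}\label{prop:face}
For any $c\in F(x)$,
\begin{equation}\label{eq:face}
F(x)=\{c'\in B:\Lambda\subset\lambda_{c'}\}=\{c'\in B: c'=c\text{ on }H(\Lambda)\}.
\end{equation}
This set is a face of $B$. If $c$ is in its relative interior, then $\lambda_c=\lambda(x)$, and $\lambda_c$ is balanced.
\end{proposition}

\begin{proof}
The first set in \eqref{eq:face} is contained in the second by Lemma~\ref{lem:aubry}, and the second in the third by Corollary~\ref{cor:equal}. The third is contained in the first by \eqref{eq:theta} and the last assertion of Lemma~\ref{lem:lower}.

If $c=\theta c'+(1-\theta)c''$ with $c',c''\in B$ and $0<\theta<1$, then the $c'$-slack of a closed orbit is at most $1/\theta$ times its $c$-slack. Hence $\lambda_c\subset\lambda_{c'}$. It follows that $F(x)$ is a face, and that $\lambda_c=\lambda(x)$ for $c$ in its relative interior.

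Fix such a $c$. Let $\phi$ vanish on $H(\Lambda)$ and be $\eps$-nonnegative on $\lambda_c$, and take $O$ from Lemma~\ref{lem:lower}. Let $\gamma$ be a closed orbit of $c$-slack $s$. If $\gamma\subset O$, then $\phi([\gamma])\geq0$. Otherwise, by Lemma~\ref{lem:aubry} and (O2), it splits into at most $Cs$ segments, each either contained in $O$ or of duration at most $2$. In both cases $\phi([\gamma])\geq-Cs$. For small $\theta>0$ we get
\[
(c-\theta\phi)([\gamma])\leq c([\gamma])+s=\ell(\gamma)
\]
for all $\gamma$, that is, $c'=c-\theta\phi\in B$. By \eqref{eq:face}, $c'\in F(x)$, so $\lambda_c\subset\lambda_{c'}$. Corollary~\ref{cor:equal} shows that $\phi$ vanishes on $H(\lambda_c)$, and Lemma~\ref{lem:dual} concludes the proof.
\end{proof}

\section{Orbit closures and proofs of theorems}\label{sec:proofs}

\subsection{Preliminaries}
The difference between the two cases of Theorem~\ref{thm:B} comes from the following fact.

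\begin{lemma}\label{lem:small}
Let $\nu$ be a connected sublamination of $\lambda_c$ which is not a closed orbit. Then $\nu$ is a Hausdorff limit of closed orbits whose slack is positive and tends to zero.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:short} and \eqref{eq:net}, any finite subset of $\nu$ is visited by closed chains in $\nu$ of arbitrarily small cost. By the closing lemma and \eqref{eq:closing}, $\nu$ is a Hausdorff limit of closed orbits with slack tending to zero. A closed orbit of zero slack lies in $\lambda_c$, which contains only finitely many closed orbits. If infinitely many terms of the sequence had zero slack, $\nu$ would be one of these.
\end{proof}

The next lemma does not use that $G$ is abelian.

\begin{lemma}\label{lem:shell}
If $y\in\cO(x)$, then $b_y\leq b_x$. Conversely, if $b_y\leq b_x<\infty$, then $\geo_{-s}y\in\cO(x)$ for some $s\geq0$.
\end{lemma}

\begin{proof}
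For fixed $q$, the function $y\mapsto b_y(q)$ is lower semicontinuous and constant on horocycles. This gives the first assertion.

Suppose that $b_y\leq b_x<\infty$. Then $b_x(y_n)\geq b_y(y_n)\geq n$, so there is $T$ with $n+d(y_n,x_T)\leq T+1/n$. Consider the path that follows $y$ up to time $n$, then a minimizing segment to $x_T$, and then the ray of $x$. It reaches $x_t$, for $t\geq T$, after length at most
\[
t+1/n\leq d(y_0,x_t)+b_x(y_0)+1.
\]
Its lift to $\D$, starting along a fixed lift of $y$, is therefore a quasi-geodesic with constants independent of $n$. Let $y^{(n)}$ be the initial vector of the geodesic ray with the same origin and the same endpoint at infinity. The Morse lemma gives $y^{(n)}\to y$. Moreover $\geo_{-s_n}y^{(n)}\in W(x)$, where $s_n=\lim_t\big(t-d_{\D}(y_0,x_t)\big)$ is computed between the lifted points. We have $-1/n\leq s_n\leq b_x(y_0)$, and we pass to a limit.
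\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}: sufficiency}
Let $\nu$ and $z_1,\dots,z_k$ be as in the statement. Write $\beta_c(y)-\beta_c(x)=s+s'$, so that $s'\geq0$, and $s'=0$ if $\nu$ is a multicurve. Fix a small $\delta>0$. We construct a route from $y$ to $x$ with cost $O(\delta)$ and excess $s+s'+O(\delta)$. Lemma~\ref{lem:route} then gives $y\in\cO(x)$.

Choose $T\geq1$ so large that $\geo_Ty$, $\geo_{\pm T}z_i$ and $\geo_Tx$ are within $\delta$ of their sheets, and the rays beyond these points have slack less than $\delta$. Work first in $\tM/H(\nu)$. Follow $y$ up to time $T$ and jump to the sheet $y^+=z_1^-$. Travel in this sheet, by a chain of cost less than $\delta$ (Lemma~\ref{lem:short}), to a point near $\geo_{-T}z_1$. Follow $z_1$ from time $-T$ to time $T$, and continue in the same way. From the last sheet $x^+$, jump to $\geo_Tx$ and follow its ray.

This chain lifts to a route from $y$ to $h\cdot x$, for some $h\in H(\nu)$, with cost $O(\delta)$ and excess $s+O(\delta)$. For each component $\nu_j$ of $\nu$, one of its links begins over a point $v_j\in\nu_j$.

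If $s'>0$, some $\nu_j$ is not a closed orbit. By Lemma~\ref{lem:small} there is a closed orbit of slack in $(0,\delta)$ that passes within $\delta$ of $v_j$ and is so close to $\nu$ that its class lies in $H(\nu)$. At $v_j$, insert a single link that goes around this orbit enough times to have slack $s'+O(\delta)$. This adds $O(\delta)$ to the cost, and changes $h$ by an element of $H(\nu)$.

The element $h$ is now fixed. By Proposition~\ref{prop:insert}, we can insert closed chains in $\nu$ at the points $v_j$, of total cost less than $\delta$, so that the route ends on $h'\cdot x$ with $h'\in H(\omega(x))$. This does not change the slack. Finally, use Proposition~\ref{prop:edit} to replace the last link by a route that ends on $x$. This changes both the cost and the slack by less than $\delta$. \qed

\subsection{Proof of Theorem~\ref{thm:B}: necessity}
Let $y^{(n)}\in W(x)$ converge to $y$. By Lemma~\ref{lem:F}, $c\in F(y)$. Since $\beta_c(y^{(n)})=\beta_c(x)$,
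\begin{equation}\label{eq:total}
\Sl_c(y^{(n)},[0,\infty))\longrightarrow\Sl_c(y,[0,\infty))+\beta_c(y)-\beta_c(x).
\end{equation}

\emph{Step I (The lamination).} Let $\tau_n(O)\in[0,\infty]$ be the time that the ray of $p(y^{(n)})$ spends in $O\subset M$. Pass to a subsequence along which $\tau_n(O)$ converges in $[0,\infty]$ for every $O$ in a countable base of open sets. Define
\[
\nu=\{v\in M:\tau_n(O)\to\infty\text{ for every open }O\ni v\}.
\]
This set is compact and invariant, and it contains $\omega(x)$ and $\omega(y)$. It lies in $\lambda_c$ by \eqref{eq:total} and Lemma~\ref{lem:aubry}.

By compactness, for large $n$ the rays spend a bounded time outside any given neighbourhood of $\nu$. By (O2), for each $r>0$ and all large $n$, the ray splits into a bounded number of intervals of length at most $2$ and of \emph{sojourns} in the $r$-neighbourhood of $\nu$. The bound depends on $r$ but not on $n$.

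If $v\in\nu$, some sojourn spends a time tending to infinity within $r$ of $v$. Together with (O1), this gives closed $\eps$-chains in $\nu$ through $v$ for every $\eps$. Thus $\nu$ is a sublamination.

\emph{Step II (The itinerary).} Fix $r$ so small that the $r$-neighbourhoods of the components of $\nu$ are disjoint and lift homeomorphically to $\tM/H(\nu)$. After passing to a subsequence, there are $R$ and times $0=t_n^0<t_n^1<\dots<t_n^k$ with the following properties. The differences $t_n^{i+1}-t_n^i$ tend to infinity. The ray of $p(y^{(n)})$ is in the $r$-neighbourhood of $\nu$ at all times farther than $R$ from the $t_n^i$. For $i\geq1$, the vectors $p(\geo_{t_n^i}y^{(n)})$ converge to some $\bar z_i\in M$.

The rays follow arbitrarily long pieces of the orbit of $\bar z_i$, so both its limit sets lie in $\nu$. These pieces are disjoint from each other and from the initial piece following $y$. Hence \eqref{eq:total} gives
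\begin{equation}\label{eq:fatou}
s:=\sum_{i=1}^k\Sl_c(\bar z_i,\R)\leq\beta_c(y)-\beta_c(x).
\end{equation}

Choose $R'>R$ so that the orbits of $p(y)$ and of the $\bar z_i$ are within $r/2$ of $\nu$ at times $t\geq R'$ and $|t|\geq R'$, respectively. Fix $n$ large, and lift $\bar z_i$ to a vector $z_i$ close to $\geo_{t_n^i}y^{(n)}$. In $\tM/H(\nu)$, the orbit of $y^{(n)}$ stays near a single sheet on each of the intervals
\begin{equation}\label{eq:intervals}
[t_n^i+R',\,t_n^{i+1}-R']\quad(0\leq i<k),\qquad[t_n^k+R',\infty).
\end{equation}
On the last interval this sheet is $x^+$. Every component of $\nu$ is visited during one of these intervals, because the time spent near it is unbounded. Therefore $z_1,\dots,z_k$ is a $\nu$-itinerary from $y$ to $x$, of slack $s$.

Suppose that $\nu$ is a multicurve. If $r$ is small, then on each interval \eqref{eq:intervals} the lifted orbit in $T^1\D$ stays within $Ce^{-a(R'-R)}$ of a single lift of a closed orbit of $\nu$. That lift has zero slack. By the triangle inequality in $\D$, the slack on the interval is at most $Ce^{-a(R'-R)}$. Letting $n\to\infty$ and then $R'\to\infty$ in \eqref{eq:total}, we obtain equality in \eqref{eq:fatou}.

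\emph{Step III (The lamination is balanced).} We apply Lemma~\ref{lem:dual}. Let $\phi$ vanish on $H(\omega(x))$ and be $\eps$-nonnegative on $\nu$. Let $\gamma$ be a closed $\eps/3$-chain in $\nu$, with links $e_1,\dots,e_m$. By Lemma~\ref{lem:H}, it suffices to prove that $\phi([\gamma])=0$.

Take $r$ small, depending on $\eps$ and $\gamma$, and split the ray of $y^{(n)}$ as in Step I. By Lemma~\ref{lem:lower}, the increment of $\phi\circ\Theta$ along this ray over any time interval is at least $-C$, where $C$ does not depend on $n$. On the other hand, $y^{(n)}$ converges to $y$ and is asymptotic to $x$, along which $\phi\circ\Theta$ is bounded. So for each $n$ the increment over $[0,t]$ is at most $C$ for all large $t$. It follows that the increment over any interval is at most $3C$.

Fix $i$ and let $v$ be the initial point of $e_i$. Some sojourn contains times $s_0<\dots<s_K$, with $K=K_n\to\infty$, at which the orbit is within $r$ of $v$, and whose gaps exceed the duration of $e_i$ by at least $1$. Close up each of the $K$ intervening segments through $v$. The classes of these loops add up to the increment of $\Theta$ over $[s_0,s_K]$, up to a bounded error. One of the loops therefore has $\phi$-value at most $C'/K$. By (O1) and the choice of $r$, it is homotopic to a closed $\eps/3$-chain in $\nu$ consisting of $e_i$ followed by a chain $\pi_i$.

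We have shown that, for any $\eta>0$, there are closed $\eps/3$-chains $e_i\pi_i$ in $\nu$ with $\phi([e_i\pi_i])<\eta$. The concatenation $\pi_m\pi_{m-1}\cdots\pi_1$ is a closed $\eps$-chain in $\nu$, of class $\sum_i[e_i\pi_i]-[\gamma]$. Since $\phi$ is nonnegative on it, $0\leq\phi([\gamma])\leq m\eta$. Thus $\phi([\gamma])=0$. \qed

\subsection{Proof of Theorem~\ref{thm:A}}
If $b_x=\infty$, the first assertion is \eqref{eq:ED}. Suppose that $b_x$ is finite and that $p(x)$ is not asymptotic to a closed geodesic. Then $\nu=\omega(x)$ is connected and balanced, and it is not a closed orbit. Theorem~\ref{thm:B}, with the empty itinerary, gives $\geo_sx\in\cO(x)$ for all $s\geq0$. Hence $\geo_s\cO(x)\subset\cO(x)$ for all $s\geq0$, and Lemma~\ref{lem:shell} gives $\cO(x)=\{y:b_y\leq b_x\}$.

By Lemma~\ref{lem:shell}, equal closures have equal Busemann functions. Conversely, let $b_x=b_y$. If these are infinite, use \eqref{eq:ED}. Otherwise $\geo_{-s}y\in\cO(x)$ for some $s\geq0$. Then $b_y+s=b_{\geo_{-s}y}\leq b_x$, so $s=0$. Thus $y\in\cO(x)$, and by symmetry $x\in\cO(y)$. \qed

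\subsection{Proof of Theorem~\ref{thm:C}}
Take $c$ in the relative interior of $F(x)$. By Proposition~\ref{prop:face}, $\lambda_c=\lambda(x)$ is balanced.

If $\geo_ty\in\cO(x)$, then $F(y)\supset F(x)$ by Lemma~\ref{lem:F}. Conversely, suppose that $F(y)\supset F(x)$, so that $\omega(y)\subset\lambda_c$. Any two sheets of $\lambda_c$ are joined by an orbit of finite slack. Indeed, lift an orbit from each to $T^1\D$, so that the backward endpoint of the first differs from the forward endpoint of the second, and take the geodesic joining these endpoints. Hence there is a $\lambda_c$-itinerary from $y$ to $x$. By Theorem~\ref{thm:B}, $\geo_ty\in\cO(x)$ for some $t$, and for all large $t$ if $\lambda_c$ is not a multicurve. This proves (i).

Only countably many weak stable leaves are asymptotic to closed geodesics, and only countably many geodesics are asymptotic to closed ones in both directions. The multicurves in Theorem~\ref{thm:B} therefore contribute countably many horocycles to $\cO(x)$, and countably many values to each set $\{t:\geo_ty\in\cO(x)\}$. The other sublaminations contribute half-lines to this set, which is closed and bounded below by Lemma~\ref{lem:F}. This proves the second sentence of (iii), and (ii) except for infiniteness. In case (iii), $\cO(x)$ contains the surface $\bigcup_{t\geq\rho}\geo_tW(x)$ for some $\rho$. It has dimension at most $2$ by Lemmas~\ref{lem:aubry} and~\ref{lem:dim}.

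Next we show that $\geo_sx\in\cO(x)$ for some $s>0$. Take $\nu=\omega(x)$ and lift an orbit of the sheet $x^+$ to $T^1\D$, with endpoints $\xi_-$ and $\xi_+$. Let $\gamma\in\pi_1(\tS)$ be nontrivial. It fixes neither endpoint, because the orbit is minimizing in $\tS$. The geodesic from $\xi_-$ to $\gamma^m\xi_+$ is a $\nu$-itinerary from $x$ to itself. As $m\to\infty$ it converges to a geodesic asymptotic to a closed geodesic of $\tS$, which has infinite slack. So its slack $s$ is positive for large $m$, and $\geo_sx\in\cO(x)$ by Theorem~\ref{thm:B}.

The vectors $\geo_{ks}x$, $k\geq0$, lie in $\cO(x)$, and on distinct horocycles because $\beta_c$ separates them. This completes (ii). Moreover $\cO(\geo_sx)\subsetneq\cO(x)$ by Lemma~\ref{lem:F}, so $\cO(x)$ is not minimal. Nor is $\tM$ minimal, since $\tS$ contains minimizing rays.

For (iv), let $x'$ be quasi-minimizing with $\omega(x')=\omega(x)=:\Lambda$. Then $F(x')=F(x)$ by \eqref{eq:face}. After applying a deck transformation and the geodesic flow to $x'$, we may assume that $x$ and $x'$ approach the same sheet of $\Lambda$ and that $\beta_c(x')=\beta_c(x)$. Theorem~\ref{thm:B}, with $\nu=\Lambda$ and the empty itinerary, shows that each lies in the orbit closure of the other. \qed

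\subsection{Proof of Theorem~\ref{thm:D}}
Let $x$ be quasi-minimizing. If $p(x)$ is not asymptotic to a closed geodesic, then $\lambda(x)\supset\omega(x)$ is not a multicurve, and (2) follows from Theorems~\ref{thm:A} and~\ref{thm:C}.

Suppose that $\omega(x)$ is a closed orbit $\gamma_0$. By Theorem~\ref{thm:C}, we must show that $\nu=\lambda(x)$ is a multicurve. We identify $\nu$ with its projection to $S$. If it has a leaf which is not closed, this leaf crosses some short transverse arc $I$ infinitely often. We can take $I$ so short that all leaves of $\nu$ cross it in the same direction. By (L1), $I\setminus\nu$ has infinitely many components, whereas $S\setminus\nu$ has finitely many. Also $I\cap\gamma_0$ is finite. Hence two distinct components of $I\setminus\nu$, not separated in $I$ by a point of $\gamma_0$, lie in the same component of $S\setminus\nu$.

Join them by a subarc $I'$ of $I$ and by an arc in $S\setminus\nu$, to form a closed curve $\kappa$. As $G=H_1(S,\Z)$, algebraic intersection with $\kappa$ defines $\phi\in G^*$, and $\phi([\gamma_0])=0$. A closed orbit close to $\nu$ meets $\kappa$ only in $I'$, always with the same sign, which we take to be positive. By the closing lemma, $\phi$ is $\eps$-nonnegative on $\nu$ for small $\eps$, and it is positive on closed $\eps$-chains through a point of $\nu\cap I'$. This contradicts Proposition~\ref{prop:face} and Lemma~\ref{lem:dual}, and proves (1).

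It remains to see that all types occur. Vectors tangent to closed geodesics of $\tS$ are of type (3). By \cite{Mas1}, a nonzero integer homology class $h$ is a positive combination of oriented closed geodesics whose weighted length is $\|h\|$. If $c\in B$ satisfies $c(h)=\|h\|$, these geodesics have zero slack, and their lifts are of type (1).

Finally, take $h\in G\otimes\R$ of norm $1$ lying in no proper rational subspace, and $c\in B$ with $c(h)=1$. By the definition of the stable norm, there are closed geodesics $\gamma_k$ with $[\gamma_k]/\ell(\gamma_k)\to h$. Their slack is $o(\ell(\gamma_k))$. By Lemma~\ref{lem:aubry}, a weak limit of their normalized length measures is an invariant measure on $\lambda_c$, and its asymptotic cycle is $h$. By (L1) and Poincar\'e recurrence, it is carried by the minimal sets of $\lambda_c$. These cannot all be closed orbits, because disjoint closed curves span an isotropic, hence proper, rational subspace. A vector over a minimal set which is not a closed orbit is of type (2). \qed

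\appendix
\section{Shadowing and dimension estimates}\label{sec:app}

\begin{lemma}\label{lem:shadow}
Let $\xi\colon[0,\infty)\to\tM$ parametrize by time a route of sufficiently small cost $\delta$. There are $z\in\tM$ and $\sigma\in\R$ with $d(z,\xi(0))+|\sigma|\leq C\delta$ and $d(\geo_{t+\sigma}z,\xi(t))\to0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Fix a large $t_0$, and put $\xi_i=\xi(it_0)$ and $e_i=d(\geo_{t_0}\xi_i,\xi_{i+1})$. Then $\sum e_i\leq C\delta$, and $\xi$ has no jumps after time $mt_0$ for some $m$. Starting from $z_m=\xi_m$, we construct by backward induction points $z_i$ on the unstable horocycle of $\xi_i$, at horocyclic distance $r_i$ from it.

Given $z_{i+1}$, the local product structure provides $\sigma_i\in\R$ and a point $z'$ on the unstable horocycle of $\geo_{t_0}\xi_i$ such that $\geo_{\sigma_i}z'\in W(z_{i+1})$. Both $|\sigma_i|$ and the horocyclic distance from $z'$ to $\geo_{t_0}\xi_i$ are at most $C_1(r_{i+1}+e_i)$, where $C_1$ does not depend on $t_0$. Put $z_i=\geo_{-t_0}z'$. If $t_0$ is large, then $r_i\leq\frac12(r_{i+1}+e_i)$. Therefore $\sum r_i\leq\sum e_i$, so the construction stays within the range of the product structure, and $\sum|\sigma_i|\leq C\delta$. Take $z=z_0$ and $\sigma=\sum\sigma_i$.
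\end{proof}

\begin{lemma}\label{lem:dim}
Let $E$ be the set of $y\in M$ whose forward limit set consists of vectors tangent to simple geodesics. Then $E$ has Hausdorff dimension at most $2$.
\end{lemma}

\begin{proof}
The set $E$ is a union of weak stable leaves, and the weak stable foliation is $C^1$ \cite{HP}. It suffices to show that $E\cap J$ has dimension zero for every compact arc $J$ of an unstable horocycle. Lift $J$ to $T^1\D$, and fix a compact fundamental domain $K\subset\D$ and a time $T\geq1$.

For each $y\in E\cap J$ there is an integer $t_0$ such that every segment of length $T$ of its geodesic after time $t_0$ stays within distance $1$ of a lift of a simple geodesic. By (L2), if $t\geq t_0$ and $y_t$ lies in a given translate of $K$, then $y_{t+T}$ lies in one of at most $CT^C$ translates. Thus the points with a given $t_0$ fall into at most $C(t_0)(CT^C)^k$ groups, according to the translate containing $y_{t_0+kT}$. Each group has diameter at most $C(t_0)e^{-akT}$. The dimension of $E\cap J$ is therefore at most $\log(CT^C)/(aT)$, and we let $T\to\infty$.
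\end{proof}

\end{document}
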